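\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\PSL{\operatorname{PSL}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[A Burgess type bound for the Green's function]{A Burgess type bound for the Green's function on the hyperbolic 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a subconvex bound of Burgess strength for the automorphic Green's function of an arbitrary cofinite subgroup of $\PSL_2(\C)$, at every pair of inequivalent points. The same bound holds for the Eisenstein series and the Niebur--Poincar\'e series.
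\end{abstract}

\maketitle

\section{Introduction}

\subsection{Burgess's bound}
Let $\chi$ be a primitive Dirichlet character of modulus $q>1$. Fourier analysis on $\Z/q\Z$ bounds the sum of $\chi$ over any interval by $O(q^{1/2}\log q)$. This is the P\'olya--Vinogradov inequality. It gives nothing for intervals shorter than $q^{1/2}$, and it leads to the convexity bound $L(1/2,\chi)\ll q^{1/4+\eps}$. Burgess went beyond both limitations.

\begin{theorem}[Burgess \cite{Bur}]\label{thm-burgess}
For $Y\geq 1$ and $\eps>0$, we have
\[
\sum_{n\leq Y}\chi(n)\ll_\eps Y^{1/2}q^{3/16+\eps},\qquad L(1/2,\chi)\ll_\eps q^{3/16+\eps}.
\]
\end{theorem}

The proof turns the sum into a bilinear form with one short variable and then estimates a fourth moment of the short sum.

\subsection{Purpose of the article}
We establish the counterpart of Theorem \ref{thm-burgess} for orbits in the hyperbolic 3-space $\H^3=\{z+rj\mid z\in\C,\ r>0\}$. Let $\Gamma\subset\PSL_2(\C)$ be any discrete cofinite subgroup and let $X=\Gamma\backslash\H^3$. We do not assume that $\Gamma$ is arithmetic or cocompact. For $\Gamma$-inequivalent points $P,Q\in\H^3$ and $\Re(s)>1$, the automorphic Green's function is
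\[
G_s(P,Q)=\frac{1}{2\pi}\sum_{\gamma\in\Gamma}\frac{e^{-s\,d(\gamma P,Q)}}{\sinh d(\gamma P,Q)},
\]
where $d$ is the hyperbolic distance. Suppose that $X$ has a cusp $\kappa$, with scaling matrix $\sigma_\kappa$ and unipotent stabilizer $\Gamma'_\kappa$, and let $\Lambda_\kappa^*$ be the dual of the associated lattice of translations. For $\nu\in\Lambda_\kappa^*$, $\nu\neq0$, we then also have the Eisenstein series and the Niebur--Poincar\'e series
\begin{align*}
E_\kappa(P,s)&=\sum_{\gamma\in\Gamma_\kappa'\backslash\Gamma}r(\sigma_\kappa^{-1}\gamma P)^{1+s},\\
F_{\kappa,\nu}(P,s)&=\sum_{\gamma\in\Gamma_\kappa'\backslash\Gamma}r(\sigma_\kappa^{-1}\gamma P)\,I_s\big(4\pi|\nu|r(\sigma_\kappa^{-1}\gamma P)\big)\,e^{2\pi i\tr(\nu z(\sigma_\kappa^{-1}\gamma P))}.
\end{align*}
For Bianchi groups, Herrero, Imamo\=glu, von Pippich, and T\'oth \cite{HIPT} computed the Fourier expansions that link these three functions. They used them to continue $G_s$ and $F_{\kappa,\nu}$ to $\Re(s)>1/2$ and to prove a Jensen--Rohrlich type formula at $s=1$. Values of $G_s$ at integers $s\geq 2$ are studied in \cite{HIPS}.

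Here we consider the size of these functions in the strip $0<\Re(s)<1$. The Green's function is the Dirichlet series of the hyperbolic lattice point problem, so its growth on vertical lines reflects the distribution of the distances $d(\gamma P,Q)$. Write $s=\sigma+it$. Spectral theory gives the convexity bound
\begin{equation}\label{convexity}
G_s(P,Q)\ll |t|^{1-\sigma+\eps},
\end{equation}
and we know of no earlier improvement for general $\Gamma$, $P$, and $Q$. Put
\[
\beta(\sigma):=\max\Big\{1-\frac{5\sigma}{4},\ \frac34(1-\sigma)\Big\},
\]
so that $\beta(\sigma)<1-\sigma$ throughout the strip. The following is our main result.

\begin{theorem}\label{mainth}
Let $P,Q\in\H^3$ be $\Gamma$-inequivalent. For fixed $0<\sigma<1$ and $\eps>0$, and for $|t|\geq2$, we have $G_{\sigma+it}(P,Q)\ll|t|^{\beta(\sigma)+\eps}$. In particular,
\[
G_{1/2+it}(P,Q)\ll |t|^{3/8+\eps}.
\]
The same bounds hold for $E_\kappa(P,s)$ and for $\Gamma(1+s)F_{\kappa,\nu}(P,s)$. They are locally uniform in $P$ and $Q$.
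\end{theorem}

The gamma factor cancels the one in the power series of $I_s$. Theorem \ref{mainth} rests on an estimate for exponential sums over orbits.

\begin{theorem}\label{thm-sum}
For all $P,Q\in\H^3$, $Y\geq2$, and $|t|\geq2$, we have
\[
\sum_{\substack{\gamma\in\Gamma\\ 2\cosh d(\gamma P,Q)\leq Y}}\big(\cosh d(\gamma P,Q)\big)^{it}\ll\big(Y^{3/2}|t|^{3/8}+Y^2|t|^{-1/4}\big)\log|t|,
\]
locally uniformly in $P$ and $Q$.
\end{theorem}

The sum has about $Y^2$ terms. The spectral expansion bounds its oscillating part by about $Y|t|$, which plays the role of the P\'olya--Vinogradov inequality and is trivial for $|t|\geq Y$. Theorem \ref{thm-sum} saves a power of $Y$ whenever $Y^\eps\leq|t|\leq Y^{4/3-\eps}$. If we put $q=t^2$ and divide by $Y$, the first term becomes $Y^{1/2}q^{3/16}$, exactly as in Theorem \ref{thm-burgess}.

The proof of Theorem \ref{thm-sum} uses no spectral theory, so it gives new information about the spectrum. For simplicity we state this for compact $X$, with an orthonormal basis of eigenfunctions $\phi_n$ of eigenvalues $1+t_n^2$.

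\begin{corollary}\label{cor-spectral}
Let $X$ be compact and let $h_0$ be the Fourier transform of a function in $C_c^\infty(\R)$. For $t\geq2$ and $t^{3/4}\leq Y\leq t^{5/4}$, we have
\[
\sum_{t_n>0}h_0(t_n-t)\,Y^{it_n}\phi_n(P)\overline{\phi_n(Q)}\ll t^2\Big(\frac{Y}{t^{5/4}}\Big)^{1/2}.
\]
\end{corollary}

The trivial bound is $t^2$, and the pre-trace formula with absolute values improves on it only for $Y<t$. Thus a wave of frequency $t$ emitted from a point cannot refocus at any point until time $(5/4-\eps)\log t$, which lies beyond the Ehrenfest time $\log t$.

Our results do not improve the exponent $3/2$ of Lax and Phillips \cite{LP} for the error term in the lattice point problem itself. By the work of Chatzakos and Dimakis \cite{ChD}, that error term has square root cancellation for cocompact groups at almost every pair of points, but their method gives no information at a prescribed pair.

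To prove Theorem \ref{thm-sum}, we cut each geodesic from $Q$ to $\gamma P$ into a long piece and a short piece of length $\frac14\log|t|$. This replaces the shifts of Burgess, and it gives a bilinear form resembling Karatsuba's sums $\sum\chi(a+b)$ over arbitrary sets \cite{Kar}. The fourth moment of the short sum is controlled by the number of approximate parallelograms among the points $1/(w-z)$, where $z$ runs through a separated set. For a single $w$ this number can be large. On average over $w$ we bound it optimally by computing a discriminant, and this takes the place of Weil's bound.

Several of these ideas have precedents. The reduction to a spacing problem is of the kind introduced by Bombieri and Iwaniec \cite{BI}. Additive energies of stereographic images appear in the work of Dyatlov and Zahl \cite{DZ}. The closest work is the nonlinear uncertainty principle of Cohen and Dyatlov \cite{CoD}, which combines an $L^4$ reduction with the nonlinearity of the phase $\log|w-z|$ and a projection theorem, for fractal subsets of $\R$.

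\subsection{Outline of the article}
Section \ref{sec-background} fixes notation that covers the three functions at once. In Section \ref{sec-bilinear}, we prove the bilinear estimate and deduce a bound for smooth sums over orbits. Section \ref{sec-continuation} provides the analytic continuation of the associated Dirichlet series. In Section \ref{sec-proof}, we prove the results stated above. Four lemmas used along the way are proved in Section \ref{sec-technical}.

\section{Background material}\label{sec-background}

\subsection{Points and horospheres}
We write $G=\PSL_2(\C)$ and $\tr(z)=z+\overline z$, and $dz$ denotes Lebesgue measure on $\C$. The volume element and the Laplacian of $\H^3$ are
\[
d\mu=\frac{dz\,dr}{r^3},\qquad \Delta=-r^2\Big(\frac{\partial^2}{\partial x^2}+\frac{\partial^2}{\partial y^2}+\frac{\partial^2}{\partial r^2}\Big)+r\frac{\partial}{\partial r}.
\]
We normalize the Haar measure of $G$ by $\int_Gf(gj)\,dg=\int_{\H^3}f\,d\mu$.

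Let $\mathcal H_1:=\H^3$, with coordinates $(w,v)$ for the point $w+vj$. Let $\mathcal H_0$ be the set of horospheres, where $(w,v)$ denotes the horosphere of euclidean diameter $v$ tangent to $\C$ at $w$. For $\iota\in\{0,1\}$, $P=z+rj$, and $Q=(w,v)\in\mathcal H_\iota$, we put
\begin{equation}\label{def-rho}
\rho(P,Q):=\frac{|z-w|^2+r^2+\iota v^2}{rv}.
\end{equation}
For $\iota=1$ this equals $2\cosh d(P,Q)$. For $\iota=0$ it is the exponential of the signed distance from $P$ to $Q$, and accordingly we put $\rho(P,Q)=h/r$ when $Q$ is the horizontal plane at height $h$. In both cases $\rho$ is $G$-invariant, and $G$ acts transitively on each of its level sets.

The measure $d\mu(Q)=dw\,dv/v^3$ on $\mathcal H_\iota$ is $G$-invariant. For $\iota=0$ this holds because $g(w,v)=(gw,|g'(w)|v)$. A direct computation shows that its image under $Q\mapsto\rho(j,Q)$ is
\begin{equation}\label{polar}
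\pi\sqrt{\rho^2-4\iota}\;d\rho .
\end{equation}

\subsection{Sums over orbits}
We treat two cases together.
\begin{enumerate}
\item[($\iota=1$)] The element $Q$ is a point, $\Gamma_0$ is the trivial group, and $\chi=1$.
\item[($\iota=0$)] The element $Q$ is the image under $\sigma_\kappa$ of the plane $r=1$, we have $\Gamma_0=\Gamma_\kappa'$, and $\chi(P)=e^{2\pi i\tr(\nu z(\sigma_\kappa^{-1}P))}$ with $\nu\in\Lambda_\kappa^*$, possibly zero.
\end{enumerate}
In the second case, $\rho(P,Q)=1/r(\sigma_\kappa^{-1}P)$. The point $P$, and the point $Q$ if $\iota=1$, range over a fixed compact set. Implied constants may depend on this set and on $\Gamma$, $\kappa$, $\nu$. It is standard (see, e.g., \cite{EGM}, Chapters 2 and 3) that the numbers $\rho(\gamma P,Q)$ are bounded away from zero and that
\begin{equation}\label{trivial}
\#\{\gamma\in\Gamma_0\backslash\Gamma\mid\rho(\gamma P,Q)\leq Y\}\ll Y^2.
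\end{equation}
For $\omega\in C_c^\infty(\R)$ and $\Re(s)>1$, we define
\begin{align*}
S_\omega(Y,t)&:=\sum_{\gamma\in\Gamma_0\backslash\Gamma}\chi(\gamma P)\,\omega\Big(\log\frac{\rho(\gamma P,Q)}{Y}\Big)\rho(\gamma P,Q)^{-it},\\
D(s)&:=\sum_{\gamma\in\Gamma_0\backslash\Gamma}\chi(\gamma P)\,\rho(\gamma P,Q)^{-1-s}.
\end{align*}

\subsection{The spectral measure}
We recall some facts from \cite{EGM}, Chapters 3--6. Parametrize the spectrum of $\Delta$ on $X$ by $1+\tau^2$, where $\tau\geq0$, apart from finitely many values $\tau\in i(0,1]$. For $P,P'\in\H^3$, let $m_{P,P'}$ be the spectral measure. It has the atoms $\phi_n(P)\overline{\phi_n(P')}$ and a continuous part given by the Eisenstein series, and it satisfies $2|m_{P,P'}|\leq m_{P,P}+m_{P',P'}$. If $g\in C_c^\infty(\R)$ is even and $h(\tau)=\int g(x)e^{i\tau x}dx$, the pre-trace formula states that
\begin{equation}\label{pretrace}
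\int h\,dm_{P,P'}=-\frac1{2\pi}\sum_{\gamma\in\Gamma}\frac{g'(d(\gamma P,P'))}{\sinh d(\gamma P,P')}.
\end{equation}
Take $g(x)=g_0(x)\cos(Tx)$, where the Fourier transform of $g_0$ is non-negative on $\R$ and at least $1$ on $[-1,1]$. Since $|g'(x)|\ll(1+T^2)|x|$, we get
\begin{equation}\label{weyl}
m_{P,P}([T,T+1])\ll 1+T^2\qquad(T\geq0).
\end{equation}
The kernel of the resolvent $R_s=(\Delta-(1-s^2))^{-1}$ is $\frac12G_s$. For $\Re(s_0)>1$, the absolutely convergent expansion
\begin{equation}\label{spectral-G}
G_s(P,Q)-G_{s_0}(P,Q)=2\int\frac{s_0^2-s^2}{(s^2+\tau^2)(s_0^2+\tau^2)}\,dm_{P,Q}(\tau)
\end{equation}
continues $G_s(P,Q)$ meromorphically to $\Re(s)>0$.

\section{Bilinear forms}\label{sec-bilinear}

We first estimate a bilinear form over arbitrary well-spaced families, and then express $S_\omega(Y,t)$ as an average of such forms.

\begin{proposition}\label{prop-bilinear}
Let $T$ be sufficiently large, $U=T^{1/4}$, and $V\geq T^{1/2}$. Let $\mathcal A$ and $\mathcal B$ be finite families of pairs $x=(z,r)$ and $y=(w,v)$, respectively, with
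\[
|z|\leq1,\quad 0\leq r\leq 2/U,\qquad |w-4|\leq1,\quad 0\leq v\leq 2/V.
\]
Assume that every disc of radius $1/U$ contains at most $C$ of the points $z$, and that every disc of radius $1/V$ contains at most $C$ of the points $w$, counted with multiplicity. Then, for $T/2\leq t\leq2T$ and $|a_x|,|b_y|\leq1$, we have
\[
\sum_{x\in\mathcal A}\sum_{y\in\mathcal B}a_xb_y\big(|z-w|^2+r^2+v^2\big)^{-it}\ll_C UV^{3/2}(T+V)^{1/2}.
\]
\end{proposition}

\begin{proof}
After splitting $\mathcal A$ into $O_C(1)$ subfamilies, we may assume that the points $z$ are at mutual distance at least $1/U$. Put
\[
f(y):=\sum_{x\in\mathcal A}a_x\big(|z-w|^2+r^2+v^2\big)^{-it}.
\]
Since $\#\mathcal B\ll V^2$, H\"older's inequality reduces the claim to
\begin{equation}\label{fourth}
\sum_{y\in\mathcal B}|f(y)|^4\ll(T^2+V^2)\,U^4 .
\end{equation}
Let $\delta:=T^{-1/2}=U^{-2}$ and $\Omega:=\{w_0\in\C: |w_0-4|\leq3/2\}$. Denote by $\mathcal B(w_0)$ the subfamily of $\mathcal B$ with $|w-w_0|\leq\delta$. Then
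\begin{equation}\label{localize}
\sum_{y\in\mathcal B}|f(y)|^4=\frac1{\pi\delta^2}\int_\Omega\sum_{y\in\mathcal B(w_0)}|f(y)|^4\,dw_0.
\end{equation}

Fix $w_0\in\Omega$. For $y\in\mathcal B(w_0)$ write $w=w_0+\delta\zeta$ and $v=\delta\eta$, so that $|\zeta|\leq1$ and $0\leq\eta\leq2$. Define $\mathcal E_x$ by
\[
t\log\big(|z-w|^2+r^2+v^2\big)=t\log\big(|z-w_0|^2+r^2\big)+2t\delta\Re\Big(\frac{\zeta}{w_0-z}\Big)+\mathcal E_x(\zeta,\eta).
\]
We claim that $\mathcal E_x$ and each of its derivatives are $O(1)$ on the cube $|\Re\zeta|,|\Im\zeta|,|\eta|\leq3$, uniformly in $x$ and $w_0$. Indeed, we have $|w_0-z|\geq3/2$. The remainder after the linear term in Taylor's formula, and its derivatives, are therefore $O(t\delta^2)=O(1)$. The exact linear term is
\[
2t\delta\,\frac{\Re\big(\zeta\,\overline{(w_0-z)}\big)}{|w_0-z|^2+r^2},
\]
and it differs from the one displayed above by a linear form with coefficients $O(t\delta r^2)=O(1)$.

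Multiply $e^{-i\mathcal E_x}$ by a smooth cutoff supported inside the cube and expand it into a Fourier series. For $|\zeta|\leq1$ and $0\leq\eta\leq2$, this gives
\[
e^{-i\mathcal E_x(\zeta,\eta)}=\sum_{n\in\Z^3}c_n(x)\,e^{2\pi i\,n\cdot(\Re\zeta,\Im\zeta,\eta)/6},\qquad c_n(x)\ll(1+|n|)^{-4}.
\]
By Minkowski's inequality, we obtain
\[
\sum_{y\in\mathcal B(w_0)}|f(y)|^4\ll\sup_{|a'_x|\leq1}\ \sum_{y\in\mathcal B(w_0)}\bigg|\sum_{x_1,x_2\in\mathcal A}a'_{x_1}a'_{x_2}\,e^{i\Re(\zeta\lambda(x_1,x_2))}\bigg|^2,
\]
where
\[
\lambda(x_1,x_2):=-2t\delta\Big(\frac1{w_0-z_1}+\frac1{w_0-z_2}\Big).
\]
We apply Lemma \ref{lem-sieve} with $L=6T^{1/2}$. A disc of radius $1/L$ in the variable $\zeta$ is a disc of radius $1/(6T)$ in the variable $w$, so we may take $M\ll1+V^2/T^2$. As $1/(2t\delta)\leq\delta$, the lemma yields
\[
\sum_{y\in\mathcal B(w_0)}|f(y)|^4\ll T\Big(1+\frac{V^2}{T^2}\Big)\mathcal N(w_0),
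\]
where $\mathcal N(w_0)$ is the number of quadruples $(z_1,z_2,z_3,z_4)$ such that
\begin{equation}\label{parallelogram}
\Big|\frac1{w_0-z_1}+\frac1{w_0-z_2}-\frac1{w_0-z_3}-\frac1{w_0-z_4}\Big|\leq U^{-2}.
\end{equation}
By Lemma \ref{lem-count}, we have $\int_\Omega\mathcal N(w_0)\,dw_0\ll U^4$. Inserting this into \eqref{localize} proves \eqref{fourth}.
\end{proof}

\begin{proposition}\label{prop-smooth}
For $Y>0$ and $t\in\R$, we have
\[
S_\omega(Y,t)\ll Y^{3/2}(1+|t|)^{3/8}+Y^2(1+|t|)^{-1/4}.
\]
The implied constant depends on $\omega$ only through its support and bounds for finitely many of its derivatives.
\end{proposition}

\begin{proof}
We use the functions $A_U$, $B_V$, $W$ and the constants $x_0$, $c_0$ of Lemma \ref{lem-weight}. By a partition of unity, we may assume that $\omega$ is supported in $(-c_0,c_0)$. By complex conjugation and \eqref{trivial}, we may also assume that $t$ is positive and large and that $Y\geq e^{x_0}t^{3/4}$. Put
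\[
U:=t^{1/4},\qquad V:=e^{-x_0}Y/U\geq t^{1/2},\qquad \omega_1(x):=\omega(x)/W(Ye^x).
\]
By Lemma \ref{lem-weight}, the derivatives of $\omega_1$ are bounded independently of $Y$ and $t$. Writing $k(\rho):=\omega_1(\log(\rho/Y))\rho^{-it}$, we have
\[
S_\omega(Y,t)=\sum_{\gamma\in\Gamma_0\backslash\Gamma}\chi(\gamma P)\,k(\rho(\gamma P,Q))\int_GA_U(g\gamma P)B_V(gQ)\,dg .
\]
We split the integral over $G$ into translates of a fundamental domain for $G/\Gamma$, indexed by $\gamma_2\in\Gamma$, and we put $\gamma_1=\gamma_2\gamma$. This gives $S_\omega(Y,t)=\int_{G/\Gamma}\Sigma(g)\,dg$ with
\[
\Sigma(g):=\sum_{\gamma_1\in\Gamma}\ \sum_{\gamma_2\in\Gamma/\Gamma_0}\chi(\gamma_2^{-1}\gamma_1P)\,A_U(g\gamma_1P)\,B_V(g\gamma_2Q)\,k\big(\rho(g\gamma_1P,g\gamma_2Q)\big).
\]
Since $G/\Gamma$ has finite volume, it suffices to bound $\Sigma(g)$ uniformly in $g$. Write $g\gamma_1P=z+rj$ and $g\gamma_2Q=(w,v)$. By Lemma \ref{lem-packing}, the pairs $(z,r)$ and $(w,\iota v)$ that contribute satisfy the hypotheses of Proposition \ref{prop-bilinear}, with $C$ independent of $g$. In particular, there are $O(U^2V^2)$ terms.

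We next remove the factor $\chi$, which is present only if $\iota=0$. In this case the element $(g\gamma_2\sigma_\kappa)^{-1}=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ maps the horosphere $(w,v)$ to the plane $r=1$, so that $w=-d/c$ and $v=|c|^{-2}$. Hence
\[
z(\sigma_\kappa^{-1}\gamma_2^{-1}\gamma_1P)=\frac ac-\frac{1}{c^2}\,\frac{\overline{z-w}}{|z-w|^2+r^2}=\frac ac+O(1/V).
\]
We may thus replace $\chi(\gamma_2^{-1}\gamma_1P)$ by a number of modulus one that does not depend on $\gamma_1$. The total error is $O(U^2V)=O(Yt^{1/4})$, which is admissible.

Finally, Fourier inversion gives
\[
k(\rho)=\int_\R\widehat\omega_1(\lambda)\,Y^{i\lambda}\rho^{-i(t+\lambda)}\,d\lambda,\qquad \widehat\omega_1(\lambda)\ll(1+|\lambda|)^{-2}.
\]
The range $|\lambda|>t/2$ contributes $O(Y^2/t)$ to $\Sigma(g)$. For $|\lambda|\leq t/2$ we insert \eqref{def-rho}, absorb the powers of $r$ and $v$ into the coefficients, and apply Proposition \ref{prop-bilinear} with $T=t$. This range contributes
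\[
\ll UV^{3/2}(t+V)^{1/2}\ll Y^{3/2}t^{3/8}+Y^2t^{-1/4},
\]
as required.
\end{proof}

\section{Analytic continuation}\label{sec-continuation}

In this section we compare the three functions of Theorem \ref{mainth} with $D(s)$, and we bound $D(s)$ near the imaginary axis. If $\iota=1$, we assume that $(P,Q)$ stays in a compact set of $\Gamma$-inequivalent pairs.

\begin{lemma}\label{lem-compare}
If $\iota=1$, the difference $\pi G_s(P,Q)-D(s)$ is holomorphic for $\Re(s)>0$. For $0<\sigma\leq2$ it is $O_\eps\big(1+(1+|t|)^{(1-\sigma)/2+\eps}\big)$.

If $\iota=0$ and $\nu=0$, then $D(s)=E_\kappa(P,s)$. If $\iota=0$ and $\nu\neq0$, the difference
\[
(2\pi|\nu|)^{-s}\,\Gamma(1+s)F_{\kappa,\nu}(P,s)-D(s)
\]
is holomorphic for $\Re(s)>0$ and bounded for $0<\sigma\leq2$.
\end{lemma}

\begin{proof}
For $d$ bounded away from zero and $\rho=2\cosh d$, we have
\[
\frac{e^{-sd}}{2\sinh d}-\rho^{-1-s}\ll\rho^{-1-\sigma}\min\Big\{1,\frac{1+|t|}{\rho^2}\Big\}.
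\]
Summing dyadically with \eqref{trivial} proves the first assertion. The second is a matter of definitions. For the third, the power series of the Bessel function gives
\[
\Gamma(1+s)I_s(x)=(x/2)^s\big(1+O(x^2)\big)
\]
for bounded $x>0$, uniformly in $\Re(s)\geq0$, and we use \eqref{trivial} again.
\end{proof}

\begin{proposition}\label{prop-convex}
The series $D(s)$ continues meromorphically to $\Re(s)>0$. It has finitely many poles there, all simple and in $(0,1]$. For $\eps\leq\sigma\leq2$ and $|t|\geq1$, we have $D(s)\ll_\eps|t|$.
\end{proposition}

\begin{proof}
For real $\tau\geq0$, we have $|s^2+\tau^2|\gg_\eps(1+\big||t|-\tau\big|)(|t|+\tau)$, and for imaginary $\tau$ we have $|s^2+\tau^2|\geq t^2$. Therefore \eqref{weyl} gives
\begin{equation}\label{L2}
\int\frac{dm_{P,P}(\tau)}{|s^2+\tau^2|^2}\ll_\eps1 .
\end{equation}

Let $\iota=1$. We use \eqref{spectral-G} with $s_0=2+it$. Then $G_{s_0}(P,Q)\ll1$ and $s_0^2-s^2\ll|t|$, so that \eqref{L2} and the Cauchy--Schwarz inequality yield $G_s(P,Q)\ll|t|$. The claim follows from Lemma \ref{lem-compare}.

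Let $\iota=0$. We argue as Goldfeld and Sarnak do in \cite{GS}. Fix a smooth function $\Phi$ on $(0,\infty)$ that equals $1$ on $(0,1]$ and $0$ on $[2,\infty)$. Let $D^\Phi(P,s)$ be the Poincar\'e series at $\kappa$ formed with the function
\[
f_s(z+rj):=\Phi(r)\,r^{1+s}e^{2\pi i\tr(\nu z)}.
\]
It differs from $D(s)$ in a bounded number of terms. Let $H_s$ be the Poincar\'e series formed with $(\Delta-(1-s^2))f_s$. For $0<\sigma\leq2$, the latter function is $O((1+|t|)r^3)$, and it vanishes for $r\geq2$.

For real $s>1$, the Fourier expansions at the cusps show that $E_\kappa(\cdot,s)$ becomes bounded on $X$ once the terms with $r(\sigma_\kappa^{-1}\gamma P)>2$ are removed. It follows that $H_s$ is a holomorphic $L^2(X)$-valued function for $\Re(s)>0$, with $\|H_s\|_2\ll1+|t|$ for $\sigma\leq 2$. It also follows that $D^\Phi(\cdot,s)\in L^2(X)$ for $\Re(s)>1$. Since $\Delta$ is essentially self-adjoint, we have $D^\Phi(\cdot,s)=R_sH_s$ in that region. The spectral expansion of $R_sH_s$ provides the continuation, and \eqref{L2} gives $|R_sH_s(P)|\ll\|H_s\|_2\ll|t|$.
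\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
Since $(1-\sigma)/2\leq\beta(\sigma)$, Lemma \ref{lem-compare} shows that it is enough to bound $D(s)$. Let $\Phi$ be as in the last proof. Its Mellin transform $\widetilde\Phi(u)$ has a single pole, at $u=0$ with residue $1$, and it decays rapidly in vertical strips. With $Z:=|t|^{5/4}$ and $\rho_\gamma:=\rho(\gamma P,Q)$, we have
\[
\sum_{\gamma\in\Gamma_0\backslash\Gamma}\chi(\gamma P)\,\rho_\gamma^{-1-s}\,\Phi(\rho_\gamma/Z)=\frac1{2\pi i}\int_{\Re(u)=1}D(s+u)\,\widetilde\Phi(u)Z^u\,du.
\]
We move the contour to $\Re(s+u)=\eps$, where $\eps<\sigma$ is smaller than all poles of $D$. The pole at $u=0$ gives $D(s)$. The poles of $D$ lie at $\Im(u)=-t$, so they contribute $O(1)$ by the decay of $\widetilde\Phi$. By Proposition \ref{prop-convex}, the new integral is
\[
\ll|t|Z^{\eps-\sigma}\leq|t|^{1-5\sigma/4+2\eps}.
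\]

A smooth dyadic partition splits the sum on the left into $O(\log|t|)$ sums $Y^{-1-\sigma}S_\omega(Y,t)$ with $1\ll Y\ll Z$, where the supports and derivatives of the weights $\omega$ are uniformly bounded. By \eqref{trivial} and Proposition \ref{prop-smooth}, each of them is
\[
\ll\min\big\{Y^{1-\sigma},\ Y^{1/2-\sigma}|t|^{3/8}\big\}.
\]
For $Y\leq|t|^{3/4}$, the first expression is at most $|t|^{3(1-\sigma)/4}$. For $|t|^{3/4}\leq Y\ll|t|^{5/4}$, the second is monotone in $Y$, and its values at the endpoints are $|t|^{3(1-\sigma)/4}$ and $O(|t|^{1-5\sigma/4})$. Hence $D(s)\ll|t|^{\beta(\sigma)+2\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sum}]
Let $\iota=1$. By summing a geometric series, it suffices to treat the terms for which $x=\log(\rho(\gamma P,Q)/Y)$ lies in $I=(-1,0]$. The Beurling--Selberg construction (see \cite{Vaa}) gives integrable functions $b^-\leq\mathbf 1_I\leq b^+$ of the form
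\[
b^\pm(x)=\int_{|\lambda|\leq|t|/2}\widehat b^\pm(\lambda)e^{-i\lambda x}\,d\lambda,\qquad\text{with }\int_\R(b^+-b^-)\,dx\ll\frac1{|t|}.
\]
In particular, $\widehat b^-(\lambda)\ll(1+|\lambda|)^{-1}$ and $\widehat b^+-\widehat b^-\ll1/|t|$. Fix $\omega\in C_c^\infty(\R)$ with $\omega\geq0$ and $\omega=1$ on $I$. Then $0\leq\mathbf 1_I-\omega b^-\leq\omega(b^+-b^-)$, so the sum in question is
\[
\ll\int_{|\lambda|\leq|t|/2}\bigg(\frac{|S_\omega(Y,\lambda-t)|}{1+|\lambda|}+\frac{|S_\omega(Y,\lambda)|}{|t|}\bigg)d\lambda.
\]
The theorem now follows from Proposition \ref{prop-smooth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-spectral}]
We may assume that $t$ is large. Write $h_0(\tau)=\int g_0(x)e^{i\tau x}dx$, and apply \eqref{pretrace} to the even function $g$ given for $x\geq0$ by $g(x)=e^{-itx}g_0(x-\log Y)$. Then
\[
h(\tau)=Y^{-it}\big(h_0(\tau-t)Y^{i\tau}+h_0(-\tau-t)Y^{-i\tau}\big).
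\]
The second term and the eigenvalues in $[0,1]$ contribute $O(1)$, because $h_0$ decays rapidly in horizontal strips. On the geometric side, we replace $d$ by $\log\rho=d+O(Y^{-2})$ and $2\sinh d$ by $\rho$. By \eqref{trivial}, this costs $O(t^2/Y)$. What remains is
\[
\frac tY\,S_{\omega}(Y,t),\qquad \omega(x)=\frac{e^{-x}}{\pi}\Big(ig_0(x)-\frac{g_0'(x)}{t}\Big).
\]
By Proposition \ref{prop-smooth}, this is $O(Y^{1/2}t^{11/8})$, and so is $t^2/Y$.
\end{proof}

\section{Technical lemmas}\label{sec-technical}

The first two lemmas were used to decompose the sums over orbits, and the last two to estimate the fourth moment.

\begin{lemma}\label{lem-packing}
Uniformly for $g\in G$, $w_0\in\C$, and $\eta>0$, there are $O(1)$ cosets $\gamma\in\Gamma/\Gamma_0$ such that $g\gamma Q=(w,v)$ satisfies $|w-w_0|\leq\eta$ and $\eta\leq v\leq2\eta$. The same holds for the points $g\gamma P$ with $\gamma\in\Gamma$.
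\end{lemma}

\begin{proof}
In the case of points, the conditions define a set whose hyperbolic diameter is bounded by an absolute constant. If $\gamma$ and $\gamma'$ both qualify, then $d(Q,\gamma^{-1}\gamma'Q)\ll1$, which leaves $O(1)$ possibilities for $\gamma^{-1}\gamma'$.

In the case of horospheres, Shimizu's lemma provides $h\geq1$ such that the distinct $\Gamma$-translates of the horoball $\sigma_\kappa\{r>h\}$ are disjoint. After applying $g$, the horoball attached to $(w,v)$ has diameter $v/h$. Disjointness of two of them means that $|w-w'|^2\geq vv'/h^2\geq\eta^2/h^2$. Thus $O(1)$ horospheres occur. Since $\Gamma_0$ has finite index in the stabilizer of $\kappa$, each of them comes from $O(1)$ cosets.
\end{proof}

Fix smooth functions $A,B\geq0$ on $\C\times\R_{>0}$, not identically zero, supported in $\{|z|\leq1,\ 1\leq r\leq2\}$ and in $\{|w-4|\leq1,\ 1\leq v\leq2\}$, respectively. Define $A_U(z+rj):=A(z,Ur)$ on $\H^3$ and $B_V(w,v):=B(w,Vv)$ on $\mathcal H_\iota$, where $B_V$ vanishes on horizontal planes.

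\begin{lemma}\label{lem-weight}
There is a function $W=W_{U,V}$ such that
\[
\int_GA_U(gP)B_V(gQ)\,dg=W(\rho(P,Q))
\]
for all $P\in\H^3$ and $Q\in\mathcal H_\iota$. Moreover, there are constants $x_0\in\R$ and $c_0>0$ such that, on $|x-x_0|\leq c_0$, the function $x\mapsto W(UVe^x)$ is smooth, bounded away from zero, and has bounded derivatives of each order, uniformly for all large $U$ and $V$.
\end{lemma}

\begin{proof}
The integral is a continuous $G$-invariant function of $(P,Q)$, hence a function of $\rho$. For a test function $f$, the invariance of $\mu$ and \eqref{polar} give
\[
\iint f(\rho(P,Q))A_U(P)B_V(Q)\,d\mu(P)\,d\mu(Q)=\pi\int f(\rho)W(\rho)\sqrt{\rho^2-4\iota}\,d\rho.
\]
After rescaling $r$ and $v$, the left hand side equals $U^2V^2\int f(UVe^x)\,p(x)\,dx$. Here $p(x)\,dx$ is the image of $A(z,r)B(w,v)\,d\mu\,d\mu$ under the map
\[
x=\log\big(|z-w|^2+U^{-2}r^2+\iota V^{-2}v^2\big)-\log(rv).
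\]
Comparing the two expressions, we find
\[
W(UVe^x)=\frac{e^{-2x}\,p(x)}{\pi\sqrt{1-4\iota(UVe^x)^{-2}}}.
\]
On the support we have $|z-w|\geq2$, so $\partial x/\partial r\leq-1/4$ for $U\geq4$. Using $x$ in place of $r$ as a variable of integration shows that $p$ is a smooth function of $(x,U^{-2},V^{-2})$, also at $U^{-2}=V^{-2}=0$. For these limiting parameters $p$ has positive integral, so it is positive at some point $x_0$. The lemma follows by continuity.
\end{proof}

\begin{lemma}\label{lem-sieve}
Let $L\geq1$, and let $\lambda_k\in\C$ be finitely many points with $|\lambda_k|\leq L$. Let $\zeta_y$ be points of the unit disc, at most $M$ of which lie in any disc of radius $1/L$. Then, for $|c_k|\leq1$, we have
\[
\sum_y\Big|\sum_kc_ke^{i\Re(\zeta_y\lambda_k)}\Big|^2\ll ML^2\,\#\{(k,k'):|\lambda_k-\lambda_{k'}|\leq1\}.
\]
\end{lemma}

\begin{proof}
We take Fourier transforms with respect to the pairing $\Re(\zeta\lambda)$. Fix a Schwartz function $\varphi$ on $\C$ with $|\varphi|\geq1$ on the unit disc and with Fourier transform supported in $|\lambda|\leq1/2$. The function
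\[
f(\zeta):=\varphi(\zeta)\sum_kc_ke^{i\Re(\zeta\lambda_k)}
\]
has Fourier transform supported in $|\lambda|\leq2L$. It is therefore reproduced by convolution with $L^2\psi(L\,\cdot)$, for a fixed Schwartz function $\psi$. By the Cauchy--Schwarz inequality,
\[
|f(\zeta_y)|^2\ll L^2\int_\C|f(\zeta)|^2\,(1+L|\zeta-\zeta_y|)^{-3}\,d\zeta.
\]
Summing over $y$ gives $O(ML^2\|f\|_2^2)$. When $\|f\|_2^2$ is expanded, the term indexed by $(k,k')$ is $O(1)$, and by Plancherel's theorem it vanishes unless $|\lambda_k-\lambda_{k'}|\leq1$.
\end{proof}

\begin{lemma}\label{lem-count}
Let $U\geq50$, and let $\mathcal Z$ be a subset of the unit disc whose points are at mutual distance at least $1/U$. Let $\mathcal N(w_0)$ be the number of quadruples in $\mathcal Z^4$ that satisfy \eqref{parallelogram}. Then we have
\[
\int_\Omega\mathcal N(w_0)\,dw_0\ll U^4.
\]
\end{lemma}

\begin{proof}
We have $\#\mathcal Z\ll U^2$, and $|w_0-z|\leq7$ for $w_0\in\Omega$ and $z\in\mathcal Z$. Suppose first that $\{z_1,z_2\}$ meets $\{z_3,z_4\}$, say $z_1=z_3$. Then \eqref{parallelogram} gives $|z_2-z_4|\leq49U^{-2}<1/U$, hence $z_2=z_4$. These quadruples contribute $O(U^4)$.

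For the remaining quadruples, put $p(w):=(w-z_1)(w-z_2)$ and $q(w):=(w-z_3)(w-z_4)$. The expression in \eqref{parallelogram} is the value at $w_0$ of $(p'q-pq')/(pq)$. Hence \eqref{parallelogram} implies
\begin{equation}\label{sublevel}
|(p'q-pq')(w_0)|\leq\eta:=7^4U^{-2}.
\end{equation}
Writing $p=w^2-s_1w+p_1$ and $q=w^2-s_2w+p_2$, we compute
\[
p'q-pq'=(s_1-s_2)w^2+2(p_2-p_1)w+(p_1s_2-p_2s_1).
\]
The discriminant of this polynomial is four times the resultant of $p$ and $q$, namely
\[
\mathfrak d=4(z_1-z_3)(z_1-z_4)(z_2-z_3)(z_2-z_4)\neq0.
\]

We claim that the set defined by \eqref{sublevel} has area at most $8\pi\eta^2/|\mathfrak d|$. If $s_1=s_2$, it is a disc of radius $\eta|\mathfrak d|^{-1/2}$. Otherwise the polynomial has two roots, at distance $|\mathfrak d|^{1/2}/|s_1-s_2|$ from each other. Every point is at least half this distance away from one of the roots. A point that satisfies \eqref{sublevel} is then within $2\eta|\mathfrak d|^{-1/2}$ of the other root, which proves the claim.

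The remaining quadruples therefore contribute
\[
\ll U^{-4}\sum_{z_1,z_2\in\mathcal Z}\bigg(\sum_{z\in\mathcal Z\setminus\{z_1,z_2\}}\frac1{|z-z_1|\,|z-z_2|}\bigg)^2.
\]
By the separation of $\mathcal Z$, the inner sum is
\[
\ll U^2\int_{|z|\leq2}\frac{dz}{(|z-z_1|+1/U)(|z-z_2|+1/U)}\ll U^2\log\frac{10}{|z_1-z_2|+1/U}.
\]
Since $\log^2|z|$ is locally integrable on $\C$, the sum of the squares of these logarithms over $z_1,z_2\in\mathcal Z$ is $O(U^4)$. The contribution is thus $O(U^{-4}\cdot U^4\cdot U^4)=O(U^4)$, and the lemma is proved.
\end{proof}

\end{document}
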